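\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\SING}{\mathrm{SING}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}

\begin{document}

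\title[Irrational components of singular matrix spaces]{Irrational components of the scheme of\\ singular matrix spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $m$-tuples of $n\times n$ matrices whose span contains no invertible matrix form a scheme $\SING_{n,m}$. We show that it has a component that is not rationally connected whenever $m\geq 4$ and $n\geq 2071$, and that it satisfies Murphy's law for $m=5$. Both results come from smooth morphisms from open subsets of $\SING_{n,m}$ to Hilbert schemes of $\PP^{m-1}$.
\end{abstract}

\maketitle

\section{Introduction}

A linear space of square matrices is \emph{singular} if it contains no invertible matrix. Such spaces occur in linear algebra, in the theory of vector bundles, and in combinatorics, and recognizing them is a central problem of algebraic complexity theory \cite{Edm,Lov}. Their parameter space is the closed subscheme
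$$\SING_{n,m}\subseteq \mathbb{A}^{mn^2}_{\ZZ}$$
of tuples $(A_1,\ldots,A_m)$ of $n\times n$ matrices, cut out by the coefficients of the polynomial $\det(x_1A_1+\cdots+x_mA_m)$. The linearly independent tuples form a $\mathrm{GL}_m$-torsor over the Fano scheme $F_{m-1}(\det_n)$ of $(m-1)$-planes on the determinant hypersurface.

The simplest singular spaces are the \emph{compression spaces}, whose members all map a fixed subspace into a fixed subspace of smaller dimension. By Kronecker's theory of pencils, there are no others when $m\leq 2$. For $m\geq 3$ there are others, such as the skew-symmetric matrices of odd size, and the classification is an old problem. It has been carried out for spaces of rank at most three by Atkinson \cite{Atk} and Eisenbud--Harris \cite{EH88}, and for basic spaces of rank four by Huang--Landsberg \cite{HL}. Further examples come from representation theory \cite{Dra,LM} and from presentations of truncated modules \cite{BFL}. The parameter spaces themselves were studied by Chan--Ilten \cite{CI}, who determined when the Fano schemes are smooth or irreducible, and by Makam--Wigderson \cite{MW}, who proved that $\SING_{n,m}$ is in general not a null cone.

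Any classification by normal forms with free parameters would give a positive answer to the following question.

\begin{problem}\label{Problem}
\emph{Is every irreducible component of $\SING_{n,m}$ over $\CC$ unirational?}
\end{problem}

We answer Problem~\ref{Problem} in the negative. For all $m\geq 4$ and $n\geq 2071$, some component of $\SING_{n,m}$ dominates the moduli space of curves of genus $22$, and hence is not even rationally connected. As $n$ grows, the dimension of the MRC quotient becomes arbitrarily large (Theorem~\ref{Main}). Moreover, every singularity type of finite type over $\ZZ$ occurs on $\SING_{n,5}$ for large $n$ (Corollary~\ref{Murphy}). The value $m=3$ is the only one for which we do not decide Problem~\ref{Problem}.

To a subscheme $Y\subseteq\PP^{m-1}$ we attach a vector
$$f=(f_1,\ldots,f_k,0,\ldots,0)^T$$
of length $n$, where the $f_i$ are a basis of the equations of $Y$ in a high degree. We then take a matrix $M$ whose rows are $n$ general linear syzygies of $f$. Clearly $\det M=0$. The work lies in proving that \emph{every} singular deformation of $M$ comes from a deformation of $Y$. In Section~\ref{SecKernel}, we show that the kernel vector $f$ deforms along with $M$. In Section~\ref{SecHilb}, we show that a long string of zeros forces the deformed vector to define a flat family.

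Studying a matrix space through its kernel and cokernel sheaves goes back to \cite{EH88}, and truncation is used to produce matrices of linear forms in \cite{BFL}. Carrying singularities between moduli spaces along smooth morphisms is the method of Vakil \cite{Vak}. Our irrational input is the family of Brill--Noether general space curves. Farkas, Pandharipande and Sammartano \cite{FPS} use this family to obtain irrational components of Hilbert schemes of points, and we bound the MRC dimension as they do.

The bound $m\geq 4$ is the number of homogeneous coordinates of $\PP^3$. The bound $n\geq 2071$ comes from a dimension count for curves of genus $22$ and degree $20$, and is unlikely to be sharp.

\section{Preliminaries}

Let $K$ be an algebraically closed field, let $S=K[x_1,\ldots,x_m]$, and let $\PP=\PP^{m-1}_K$. We identify a tuple $(A_1,\ldots,A_m)$ with the matrix of linear forms $M=\sum x_iA_i$. The \emph{rank} of $M$ is its rank over the fraction field of $S$. For a vector $f$ of forms, $V(f)\subseteq\PP$ denotes the common zero locus of its entries. The empty set has infinite codimension.

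If $M$ has rank $n-1$, then its kernel in $S^n$ is generated by a single vector $f$, whose entries are coprime forms of the same degree. Since $M\cdot\adj M=0$, the adjugate factors as
$$\adj M=fu^T$$
for a nonzero vector $u$ of forms.

Throughout, $(C,\mm)$ denotes an Artinian local ring with residue field $K$, and $S_C=C[x_1,\ldots,x_m]$. We do not require $C$ to contain a field. The local rings of $\PP_C^{m-1}$ are Cohen--Macaulay, so the grade of an ideal in them equals its height.

We use the Hilbert--Burch theorem \cite[Theorem 20.15]{Eis} in the following form. Let $O$ be a Noetherian local ring, let $B$ be an $n\times(n-1)$ matrix over $O$, and let $\Delta$ be the row of signed maximal minors of $B$. If the ideal $(\Delta)$ is the unit ideal or has grade at least $2$, then the sequences
\begin{equation}\label{HB}
0\to O^{n-1}\xrightarrow{\,B\,}O^n\xrightarrow{\,\Delta\,}O
\qquad\text{and}\qquad
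0\to O\xrightarrow{\,\Delta^T\,}O^n\xrightarrow{\,B^T\,}O^{n-1}
\end{equation}
are exact. The second follows from the first because $\mathrm{Hom}((\Delta),O)=O$. Conversely, if $B$ is injective and its cokernel is isomorphic to an ideal $J$, then $J=t\cdot(\Delta)$ for some $t\in O$.

Let $Y\subseteq\PP$ be a subscheme with saturated ideal $I$, and suppose that the ideal sheaf $\cI_Y$ is $a$-regular. Then the truncation $I_{\geq a}$ has a linear resolution \cite{EG}. In particular, it is generated by $I_a$, and the syzygies of a basis of $I_a$ are generated by the linear ones.

Birational properties of a component always refer to its reduced structure. A unirational complex variety is rationally connected. A dominant rational map from a complex variety $X$ to a variety that is not uniruled factors through the maximal rationally connected (MRC) quotient of $X$; see \cite[Section IV.5]{Kol}.

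A \emph{singularity type} is an equivalence class of pointed schemes of finite type over $\ZZ$, for the relation generated by smooth morphisms. A collection of schemes satisfies \emph{Murphy's law} if every singularity type occurs on one of them \cite{Vak}.

\section{Lifting the kernel vector}\label{SecKernel}

The equation $\det M=0$ does not mention a kernel vector, and the degree of that vector can jump in a family. The next result is a general criterion for it to deform along with $M$.

\begin{thm}\label{Kernel}
Let $M$ be an $n\times n$ matrix of linear forms of rank $n-1$. Write $\adj M=fu^T$, where $f\in S_a^n$ generates the kernel of $M$. Assume that
\begin{equation}\label{Codim}
\operatorname{codim}V(f)\geq2,\qquad \operatorname{codim}V(u)\geq2,\qquad \operatorname{codim}\big(V(f)\cap V(u)\big)\geq3.
\end{equation}
Let $\wt M$ be a matrix of linear forms over $C$ that lifts $M$ and satisfies $\det\wt M=0$. Then $f$ has a lift $\wt f\in (S_C)_a^n$ with $\wt M\wt f=0$. This lift is unique up to a unit of $C$.
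\end{thm}

\begin{proof}
Let $U=\PP\setminus(V(f)\cap V(u))$, and let $U_C\subseteq\PP^{m-1}_C$ be the open subscheme with the same points. Consider the sheaf
$$\cL=\ker\big(\wt M\colon \OO_{U_C}(a)^n\to\OO_{U_C}(a+1)^n\big).$$
We claim that each stalk $\cL_p$ is free of rank one, with a generator that reduces modulo $\mm$ to a unit multiple of $f$. Let $O$ be the local ring of $U_C$ at $p$, and trivialize $\OO(1)$ near $p$.

Suppose first that $f(p)\neq0$, say $f_n(p)\neq 0$. Let $B$ consist of the first $n-1$ columns of $\wt M$. Its row $\Delta$ of signed maximal minors is the last row of $\adj\wt M$, which reduces to $f_nu^T$. Since $V(u)$ has codimension at least $2$, the first sequence in \eqref{HB} is exact. The equation $\det\wt M=0$ says that $\Delta$ annihilates the last column of $\wt M$. That column therefore equals $Bw$ for some $w\in O^{n-1}$. As $B$ is injective, $\cL_p$ is freely generated by $(-w,1)$. The reduction of this vector lies in the kernel of $M$ and has last entry $1$, so it equals $f/f_n$.

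Suppose next that $u(p)\neq0$, say $u_n(p)\neq0$. Let $B^T$ consist of the first $n-1$ rows of $\wt M$. Now $\Delta^T$ is the last column of $\adj\wt M$, which reduces to $u_nf$. Since $V(f)$ has codimension at least $2$, the second sequence in \eqref{HB} shows that $\Delta^T$ freely generates $\ker B^T$. We have $\cL_p\subseteq\ker B^T$, and $\wt M\Delta^T=0$ because $\det\wt M=0$. Hence $\Delta^T$ freely generates $\cL_p$. This proves the claim.

Thus $\cL$ is an invertible sheaf on $U_C$, and $f$ trivializes $\cL/\mm\cL$. The complement of $U$ has codimension at least $3$ in a smooth variety, so
\begin{equation}\label{Depth}
H^i(U,\OO(t))=H^i(\PP,\OO(t))\qquad\text{for $i=0,1$ and all $t$.}
\end{equation}
In particular, $H^1(U,\OO)=0$. Each quotient $\mm^j\cL/\mm^{j+1}\cL$ is a direct sum of copies of $\OO_U$, and therefore $H^1(U_C,\mm\cL)=0$. Consequently, $f$ lifts to a section $\wt f$ of $\cL$, and this section generates $\cL$.

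By \eqref{Depth} and induction on the length of $C$, we have $H^0(U_C,\OO(t))=(S_C)_t$ for $t\geq0$. The case $t=a$ shows that the entries of $\wt f$ are forms of degree $a$. The case $t=0$ shows that $H^0(U_C,\cL)=C\wt f$, which gives uniqueness.
\end{proof}

\section{Smooth maps to Hilbert schemes}\label{SecHilb}

In this section, we identify an open subset of $\SING_{n,m}$ with an open subset of a bundle over a Hilbert scheme, and deduce the main results.

Let $Y\subseteq\PP$ be a nonempty closed subscheme such that
\begin{equation}\label{Hyp}
\text{$\operatorname{codim}Y\geq2$, and no closed point of $Y$ is an associated point.}
\end{equation}
Let $I$ be its saturated ideal and let $R=S/I$. Fix $a$ such that $\cI_Y$ is $a$-regular, and fix a basis $f_1,\ldots,f_k$ of $I_a$. Let $Z\subseteq S_1^k$ be the space of linear syzygies of this basis, and put
$$\beta=\dim Z,\qquad q=\dim R_a.$$

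\begin{lemma}\label{Expand}
There is an integer $e\geq1$ such that
$$\dim (S_1W)\geq\dim W+e$$
for every nonzero subspace $W\subseteq R_a$. If $Y$ is integral and lies in no hyperplane, one can take $e=m-1$.
\end{lemma}

\begin{proof}
Choose $x\in S_1$ that is a nonzerodivisor on $R$. If $\dim(S_1W)\leq\dim W$, then $S_1W=xW$, and hence $S_tW=x^tW$ for all $t$. The submodule $SW\subseteq R$ then has Krull dimension one. Its minimal primes are associated primes of $R$ that define closed points of $\PP$, contrary to \eqref{Hyp}. So $e=1$ always works.

If $Y$ is integral and lies in no hyperplane, then the kernel of $S_1\otimes W\to R_{a+1}$ contains no nonzero decomposable tensor. Its projectivization misses the Segre variety, which has dimension $m+\dim W-2$. The kernel therefore has codimension at least $m+\dim W-1$.
\end{proof}

Fix such an $e$, and let $n$ be any integer with
\begin{equation}\label{Bound}
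n>k\qquad\text{and}\qquad n\geq\beta+\frac{(q+\beta-k)^2}{4e}.
\end{equation}
Put $f=(f_1,\ldots,f_k,0,\ldots,0)^T\in S_a^n$. The linear syzygies of $f$ form the space
$$E=Z\oplus S_1^{n-k},$$
whose elements we write as rows $(\alpha,\gamma)$. The matrices of linear forms with $Mf=0$ are the elements of $E^n$. We need two properties of a general such matrix.

\begin{lemma}\label{General}
A general $M\in E^n$ has rank $n-1$, has kernel generated by $f$, and satisfies \eqref{Codim}.
\end{lemma}

\begin{proof}
Let $\cS$ be the kernel of $f^T\colon\OO^n\to\OO(a)$. It is reflexive of rank $n-1$, so it is locally free outside a closed set $\Sigma$ of codimension at least $3$. Since the syzygies of $f_1,\ldots,f_k$ are generated by $Z$, the space $E$ generates $\cS(1)$.

Let $D\subseteq\PP\setminus\Sigma$ be the locus where the rows of $M$ fail to generate $\cS(1)$. Among $n$-tuples of vectors in a space of dimension $n-1$, those that do not span have codimension $2$. Hence, for each $p\notin\Sigma$, the condition $p\in D$ has codimension $2$ in $E^n$. It follows that, for general $M$,
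$$\dim D\leq\dim\PP-2\qquad\text{and}\qquad\dim(D\cap Y)\leq\dim Y-2.$$
In particular, $M$ has rank $n-1$. The entries of $f$ are coprime because $V(f)=Y$. So $f$ generates the kernel, and we can write $\adj M=fu^T$.

Let $p\notin\Sigma\cup D$. For some $j$, the rows of $M$ other than the $j$-th form a basis of $\cS(1)_p$. They give a resolution
$$0\to\OO_p^{n-1}\to\OO_p^n\to\cI_{Y,p}\to0$$
whose maximal minors are the elements $\pm u_jf_i$. By the converse part of the Hilbert--Burch theorem, $\cI_{Y,p}=tu_j\cI_{Y,p}$ for some $t\in\OO_p$. Nakayama's lemma shows that $u_j$ is a unit at $p$. Thus $V(u)\subseteq\Sigma\cup D$, and \eqref{Codim} follows.
\end{proof}

\begin{lemma}\label{Rigid}
A general $M\in E^n$ has the following property. Let $\mu\colon Z\to R_{a+1}$ be a linear map and let $v=(v_{k+1},\ldots,v_n)\in R_a^{n-k}$. If
\begin{equation}\label{Rows}
\mu(\alpha)+\sum_{j>k}\gamma_jv_j=0\qquad\text{for every row $(\alpha,\gamma)$ of $M$,}
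\end{equation}
then $\mu=0$ and $v=0$.
\end{lemma}

\begin{proof}
The property is the injectivity of a linear map that depends algebraically on $M$. It is therefore enough to find one matrix that has it. Let the first $\beta$ rows be $(\alpha,0)$, where $\alpha$ runs through a basis of $Z$. These rows force $\mu=0$. Let the remaining rows be $(0,\gamma)$, where $\gamma$ runs through the rows of a general $(n-\beta)\times(n-k)$ matrix $G$ of linear forms. We must show that
$$G\colon R_a^{n-k}\to R_{a+1}^{n-\beta}$$
is injective.

Consider the points $[v]\in\PP(R_a^{n-k})$ whose entries span a subspace $W$ of a given dimension $s\geq1$. They form a set of dimension at most $s(q-s)+s(n-k)-1$. For each such $v$, the equation $Gv=0$ imposes $\dim(S_1W)\geq s+e$ independent linear conditions on each row of $G$. So a general $G$ annihilates none of these vectors, provided that
$$(n-\beta)(s+e)\geq s(q-s)+s(n-k).$$
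This inequality is equivalent to $(n-\beta)e\geq s(q+\beta-k-s)$, which holds for all $s$ by \eqref{Bound}.
\end{proof}

We now let $Y$ and $f$ vary. Let $H\subseteq\Hilb(\PP^{m-1}_\ZZ)$ be the open subscheme parametrizing subschemes with $a$-regular ideal sheaf and with the same Hilbert polynomial as $Y$. For $t\geq a$, their equations of degree $t$ form a subbundle $\cI_t$ of the trivial bundle of forms of degree $t$ on $H$, compatibly with base change.

In the projective bundle of lines in $\cI_a^{\oplus n}$, let $P$ be the open subscheme of vectors whose entries span $\cI_a$. On $P$, pairing a row of linear forms with the tautological vector gives a surjection
$$\OO_P^{\oplus mn}\to\cI_{a+1}\otimes\OO_P(1).$$
Its kernel $\mathcal{E}$ is a vector bundle. Let $\cB$ be the total space of $\mathcal{E}^{\oplus n}$. Its points are the triples $(Y',[f'],M')$ in which the entries of $f'$ span the equations of $Y'$ of degree $a$, and $M'f'=0$. The projection
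$$\pi\colon\cB\to H$$
is smooth and surjective. Over $\CC$, the preimage of a component $H_0$ of $H$ is a component of $\cB$, and it is birational to the product of $H_0$ with a projective space.

On $\cB$ we have $\det(M')f'=\adj(M')M'f'=0$. Locally on $\cB$, some entry of $f'$ has a coefficient that is a unit, and such a polynomial is a nonzerodivisor. Hence $\det M'=0$, and we obtain a morphism
$$\Phi\colon\cB\to\SING_{n,m},\qquad (Y',[f'],M')\mapsto M'.$$

\begin{thm}\label{Transfer}
Assume \eqref{Hyp} and \eqref{Bound}, and let $M\in E^n$ be general. Then $\Phi$ is an open immersion on a neighborhood of $b=(Y,[f],M)$. In particular, an open subscheme of $\SING_{n,m}$ admits a smooth morphism to $\Hilb(\PP^{m-1}_\ZZ)$ that sends $M$ to $Y$.
\end{thm}

\begin{proof}
Choose $M$ as in Lemmas~\ref{General} and~\ref{Rigid}. We first prove that $\Phi$ is \'etale at $b$. By the infinitesimal criterion, it suffices to show the following for every $C$: each lift $\wt M$ of $M$ with $\det\wt M=0$ is the image of a unique $C$-point of $\cB$ lifting $b$.

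Theorem~\ref{Kernel} gives a lift $\wt f$ of $f$ with $\wt M\wt f=0$, unique up to a unit. In any $C$-point of $\cB$, the subscheme is cut out by the entries of the vector. This proves uniqueness.

For existence, let $\wt I_a\subseteq(S_C)_a$ be the span of $\wt f_1,\ldots,\wt f_k$. Among the products $x_if_j$ with $j\leq k$, choose a basis of $I_{a+1}$. The corresponding standard basis vectors of $S_1^k$ span a complement $Z'$ of $Z$. Let $\wt I_{a+1}$ be the span of the corresponding products $x_i\wt f_j$. Both $\wt I_a$ and $\wt I_{a+1}$ are free direct summands, so the quotients
$$Q_a=(S_C)_a/\wt I_a,\qquad Q_{a+1}=(S_C)_{a+1}/\wt I_{a+1}$$
are free $C$-modules, with reductions $R_a$ and $R_{a+1}$. We claim that
\begin{equation}\label{Claim}
\wt f_j\in\wt I_a\ \text{ for all $j>k$},\qquad x_i\wt f_j\in\wt I_{a+1}\ \text{ for all $i$ and all $j\leq k$}.
\end{equation}

Let $\mathfrak a\subseteq\mm$ be the ideal generated by the coordinates of the classes of these elements in $Q_a$ and $Q_{a+1}$. Suppose that $\mathfrak a\neq0$. Choose an ideal $\mathfrak b$ with $\mm\mathfrak a\subseteq\mathfrak b\subset\mathfrak a$ and $\dim_K\mathfrak a/\mathfrak b=1$. After replacing $C$ by $C/\mathfrak b$, we have $\mathfrak a=(\epsilon)$ with $\epsilon\neq0$ and $\mm\epsilon=0$. Then $\epsilon Q_a\cong R_a$ and $\epsilon Q_{a+1}\cong R_{a+1}$.

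For $j>k$, the class of $\wt f_j$ in $Q_a$ is $\epsilon v_j$ for some $v_j\in R_a$. Likewise, there is a $K$-linear map $\mu\colon S_1^k\to R_{a+1}$ such that
$$\sum_{j\leq k}\wt\alpha_j\wt f_j=\epsilon\mu(\alpha)\quad\text{in }Q_{a+1}$$
for every $\wt\alpha\in(S_C)_1^k$ with reduction $\alpha$. By construction, $\mu$ vanishes on $Z'$.

For $j>k$, write
$$\wt f_j=\sum_{i\leq k}c_{ji}\wt f_i+\epsilon\wt v_j,$$
where the form $\wt v_j$ represents $v_j$. Since $f_j=0$, all the $c_{ji}$ lie in $\mm$. Let $\wt\ell$ be a linear form with reduction $\ell$. The class of $\wt\ell\,\wt f_i$ lies in $\epsilon Q_{a+1}$ for $i\leq k$, so it is annihilated by $c_{ji}$. Hence the class of $\wt\ell\,\wt f_j$ in $Q_{a+1}$ is $\epsilon\ell v_j$.

Reading the equation $\wt M\wt f=0$ in $Q_{a+1}$ now gives exactly \eqref{Rows}. By Lemma~\ref{Rigid}, we have $v=0$ and $\mu|_Z=0$. Therefore $\mu=0$, and so $\mathfrak a=0$. This contradiction proves \eqref{Claim}.

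By \eqref{Claim}, the forms $\wt f_1,\ldots,\wt f_k$ define a surjection $(S_C)_1^k\to\wt I_{a+1}$ of free $C$-modules. It splits, so its kernel surjects onto $Z$. Since $Z$ generates the syzygies of $f_1,\ldots,f_k$, every syzygy lifts. Thus $S_C/(\wt f_1,\ldots,\wt f_k)$ is flat over $C$, and it defines a $C$-point $\wt Y$ of $H$. The equations of $\wt Y$ of degree $a$ form a direct summand of rank $k$ that contains $\wt I_a$, and hence equals $\wt I_a$. By \eqref{Claim} again, this is the span of all the entries of $\wt f$. So $(\wt Y,[\wt f],\wt M)$ is the required $C$-point, and $\Phi$ is \'etale at $b$.

Let $\cU\subseteq\cB$ be an open neighborhood of $b$ on which $\Phi$ is \'etale and $M'$ has rank $n-1$. At a geometric point of $\cU$, the subscheme $Y'$ has codimension at least $2$, so the entries of $f'$ are coprime. Hence $f'$ generates the kernel of $M'$, and $M'$ determines both $[f']$ and $Y'$. Thus $\Phi|_{\cU}$ is \'etale and universally injective, which makes it an open immersion.
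\end{proof}

\begin{thm}\label{Main}
Work over $\CC$, and let $m\geq4$.
\begin{enumerate}
\item For every $n\geq2071$, the scheme $\SING_{n,m}$ has an irreducible component that is not rationally connected.
\item For every $g\geq22$ and all sufficiently large $n$, it has a component whose MRC quotient has dimension at least $3g-3$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $m=4$. Fix $g\geq22$, and choose $d$ with $g-4(g-d+3)\geq0$. By Brill--Noether theory, a general curve of genus $g$ embeds in $\PP^3$ as a nondegenerate curve of degree $d$; see \cite{EH83}. These curves form a component $H_{d,g}$ of $\Hilb(\PP^3)$ that dominates the moduli space $\cM_g$.

A general member $Y$ of $H_{d,g}$ is smooth and connected, so it satisfies \eqref{Hyp}. Let $n$ satisfy \eqref{Bound}. The component $\pi^{-1}(H\cap H_{d,g})$ of $\cB$ contains the point $b$ of Theorem~\ref{Transfer}. Hence the closure $\cC$ of its image is a component of $\SING_{n,4}$, and $\cC$ is birational to the product of $H_{d,g}$ with a projective space. We obtain a dominant rational map
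$$\cC\dashrightarrow\cM_g.$$
The space $\cM_g$ is of general type for $g\geq22$ \cite{HM,EH87,FJP}. So the MRC quotient of $\cC$ has dimension at least $3g-3$, which proves (2).

For (1), take $g=22$ and $d=20$, so that $g-4(g-d+3)=2$. The maximal rank theorem \cite{BE,Lar} states that, for general $Y$, each restriction map $S_t\to H^0(\OO_Y(t))$ is injective or surjective. Since
$$\dim S_7=120\qquad\text{and}\qquad h^0(\OO_Y(7))=119,$$
we get $H^1(\cI_Y(7))=0$. Also, $H^2(\cI_Y(6))=H^1(\OO_Y(6))=0$ and $H^3(\cI_Y(5))=0$. We may therefore take $a=8$. Then
$$q=139,\qquad k=165-139=26,\qquad\dim I_9=220-159=61,$$
and $\beta=4\cdot26-61=43$. Lemma~\ref{Expand} allows $e=3$, and \eqref{Bound} becomes
$$n\geq43+\frac{156^2}{12}=2071.$$

Now let $m>4$. Forgetting the last $m-4$ matrices gives a morphism $\SING_{n,m}\to\SING_{n,4}$, and appending zero matrices gives a section. Let $\cC'$ be a component of $\SING_{n,m}$ that contains the image of $\cC$ under this section. The image of $\cC'$ in $\SING_{n,4}$ is irreducible and contains the component $\cC$, so it equals $\cC$. Hence $\cC'$ also dominates $\cM_g$.
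\end{proof}

\begin{cor}\label{Murphy}
Every singularity type occurs on $\SING_{n,5}$ for all sufficiently large $n$. The same holds for $\SING_{n,6}$.
\end{cor}

\begin{proof}
By \cite[Main Theorem 1.1]{Vak}, Murphy's law holds for the Hilbert scheme of surfaces in $\PP^4$ and for the Hilbert scheme of smooth surfaces in $\PP^5$. The surfaces in $\PP^4$ used there are general projections of smooth surfaces, so they are reduced and of pure dimension $2$. In both cases \eqref{Hyp} holds, and Theorem~\ref{Transfer} applies.
\end{proof}

For example, $\SING_{n,5}$ has generically nonreduced components for large $n$. For every prime $p$ and large $n$, it also has components lying entirely in characteristic $p$. Their general members are singular spaces that do not lift to characteristic zero.

\begin{remark}
Since $n>k$, the last column of $M\in E^n$ is arbitrary. If $n\geq m$, the $m$ coefficient matrices of a general $M$ are therefore linearly independent. A $\mathrm{GL}_m$-torsor is Zariski locally trivial. Hence Theorem~\ref{Main} also holds for the Fano scheme $F_3(\det_n)$, and Corollary~\ref{Murphy} holds for $F_4(\det_n)$ and $F_5(\det_n)$.
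\end{remark}

\section{Questions}

The appearance of Hilbert schemes is no accident, since every component of $\SING_{n,m}$ is built in the same way as $\cB$. Work over $\CC$, and let $T(a,k,k')$ be the locally closed subset of the Grassmannian consisting of the subspaces $J\subseteq S_a$ with $\dim J=k$ and $\dim(S_1J)=k'$.

\begin{prop}
Every component $\cC$ of $\SING_{n,m}$ is birational to the product of a projective space with a component of some $T(a,k,k')$.
\end{prop}

\begin{proof}
Let $M\in\cC$ be general, so that it lies on no other component. Suppose that its rank is at most $n-2$. Then for a constant matrix $A$ of rank one, the line $M+tx_1A$ lies in $\SING_{n,m}$, and hence in $\cC$. For general $A$ and $t$ the rank goes up, which contradicts the generality of $M$. So $M$ has rank $n-1$.

The span of the entries of the kernel vector now defines a rational map from $\cC$ to a component $T$ of some $T(a,k,k')$. The triples $(J,[f],M)$ with $J\in T$ spanned by the entries of $f$, and with $Mf=0$, form an irreducible variety. As before, it is birational to the product of $T$ with a projective space. Its image in $\SING_{n,m}$ contains a dense subset of $\cC$, so it lies in $\cC$. On the nonempty open set where $M$ has rank $n-1$ and the entries of $f$ are coprime, the matrix $M$ determines the triple. The map to $\cC$ is therefore birational.
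\end{proof}

No nonempty subscheme of $\PP^2$ satisfies \eqref{Hyp}, so Theorem~\ref{Transfer} says nothing about nets.

\begin{question}
Is every component of $\SING_{n,3}$ unirational?
\end{question}

There is a wide gap between the sizes reached by the classification results and the bound in Theorem~\ref{Main}.

\begin{question}
What is the least $n$ for which some $\SING_{n,m}$ has a component that is not unirational?
\end{question}

Our construction treats rows and columns very differently. For a symmetric matrix, $u$ is a multiple of $f$, so the criterion \eqref{Codim} becomes much more restrictive.

\begin{question}
Do the schemes of singular spaces of symmetric matrices, or of skew-symmetric matrices of even size, have irrational components? What about spaces of nilpotent matrices?
\end{question}

\end{document}
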